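# Linear-size non-crossing spanners on every surface, and linear-size distance-approximating minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distances between $k$ terminals of any weighted planar graph are preserved up to a factor $1+\varepsilon$ by a subgraph with only $k\varepsilon^{-3/2}\operatorname{polylog}(1/\varepsilon)$ branch vertices. This is optimal up to the factor $\operatorname{polylog}(1/\varepsilon)$. For graphs of genus $g$ we obtain size linear in $k+g$, and for graphs excluding a fixed minor, size linear in $k$. Consequently, $k$ points on any surface of genus $g$, with any geodesic metric, have a non-crossing Steiner $(1+\varepsilon)$-spanner of size $O_\varepsilon(k+g)$.

## 1. Introduction

Let $G$ be a graph with positive edge lengths, let $T$ be a set of $k$ *terminals*, and let $0<\varepsilon\le 1/2$. A **$(1+\varepsilon)$-spanner** is a subgraph $H$ with $d_H(a,b)\le(1+\varepsilon)d_G(a,b)$ for all $a,b\in T$. Its **size** is the number of edges left after suppressing all non-terminals of degree two.

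The suppressed graph is a topological minor of $G$. It is therefore a *distance-approximating minor*, and a *planar emulator* if $G$ is planar. If $G$ is an overlay of shortest paths on a surface, it is a *non-crossing Steiner spanner*.

### Previous results

Write $n$ for the number of vertices and $\Phi$ for the ratio of the longest edge to the shortest.

- Krauthgamer, Nguyen and Zondiner [KNZ] gave exact minors of size $O(k^4)$, and a lower bound $\Omega(k/\varepsilon)$ for approximate minors of planar graphs. Cheung, Goranci and Henzinger [CGH] gave planar approximate minors of size $(k/\varepsilon)^2\operatorname{polylog}k$.
- Chang, Krauthgamer and Tan [CKT] gave planar emulators, which need not be minors, of size $k(\log k/\varepsilon)^{O(1)}$.
- Chang and Conroy [CC] gave minors of size $k\operatorname{poly}(\log n,\log\Phi,1/\varepsilon)$ for planar and minor-free graphs. They asked whether the dependence on $\Phi$ can be removed.
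- In the Euclidean plane, Bhore et al. [B+26] gave non-crossing Steiner spanners of size $O(k\varepsilon^{-3/2})$, and a lower bound $\Omega_\mu(k\varepsilon^{-3/2+\mu})$ for every $\mu>0$.
- Kisfaludi-Bak and van Wordragen [KW] obtained $O(k\varepsilon^{-2})$ in the hyperbolic plane and $O(k\varepsilon^{-3/2}+g\varepsilon^{-2})$ on closed hyperbolic surfaces. They asked for the Euclidean bound in the hyperbolic plane, and for sparse and light spanners on general smooth or polyhedral surfaces.

For general planar metrics, linear size was known when crossings are allowed (see [B+25]).

### New results

**Theorem 1.** If $G$ has Euler genus $g$, it has a $(1+\varepsilon)$-spanner of size
$$O\big((k\varepsilon^{-3/2}+g\varepsilon^{-3})\log^{O(1)}(1/\varepsilon)\big).$$
Given an embedding, the spanner can be computed in polynomial time.

**Theorem 2.** For $\varepsilon\le1/16$ and $k\ge\varepsilon^{-1/2}$, there is a planar graph with $k$ terminals in which every $(1+\varepsilon)$-spanner has size $\Omega(k\varepsilon^{-3/2})$.

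**Theorem 3.** For fixed $h$, every $K_h$-minor-free graph has a $(1+\varepsilon)$-spanner of size $k\operatorname{poly}(1/\varepsilon)$.

**Corollary 4.** Let $\Sigma$ be a surface of Euler genus $g$, possibly with boundary, with any geodesic metric. For any $k$ points of $\Sigma$, there is a graph embedded in $\Sigma$ that preserves their distances up to $1+\varepsilon$ and whose number of edges is bounded as in Theorem 1. Its edges are arcs, weighted by their lengths. In the hyperbolic plane, $O(k\varepsilon^{-3/2}\log^{O(1)}(1/\varepsilon))$ non-crossing straight segments suffice.

Thus the Euclidean exponent $3/2$ holds for every planar metric. Our spanners can also be made light, because they are subgraphs. It suffices to apply the theorems to the light subset spanner of [Kl] for planar graphs, or of [CFKL] for minor-free graphs. In the planar case the total length is $O(\varepsilon^{-4})$ times that of a minimum Steiner tree.

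We do not claim that the genus term is optimal; on closed hyperbolic surfaces the bound of [KW] remains better. Theorem 2 concerns subgraphs, not minors with arbitrary new weights. Theorem 3 uses the construction of [CC], whereas Theorem 1 uses only classical separator theorems.

**Outline.** Section 3 shows that about $1/\varepsilon$ shortest paths suffice to route $\varepsilon^{-1/2}$ arbitrary sources to all points of a path. Section 4 dissects a planar graph along geodesics, at a scale where about $\varepsilon^{-1/2}$ terminals are nearby. Section 5 builds a spanner from about $k\sqrt\varepsilon$ bundles of about $1/\varepsilon$ paths each, such that few pairs of bundles meet. Section 6 removes the dependence on $n$ and $\Phi$.

## 2. Preliminaries

We write $|P|$ for the length of a path. A *geodesic* is a shortest path of $G$. Let $\beta(H)=|E(H)|-|V(H)|+\#\text{components}$ be the cycle rank.

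To *reduce* a spanner, repeatedly delete loops, longer parallel edges and non-terminals of degree at most one, and suppress non-terminals of degree two. Terminal distances do not change, and all remaining non-terminals have degree at least three. Counting degrees shows that the reduced graph has at most
$$3\beta(H)+2k \tag{1}$$
edges. So it suffices to bound $\beta$.

Let $\kappa(P,P')$ be the number of components of $P\cap P'$. Adding paths one at a time gives
$$\beta(P_1\cup\dots\cup P_m)\le\sum_{i<j}\kappa(P_i,P_j). \tag{2}$$

In Sections 3–5 all lengths lie in $[1,\Phi]$, and we assume that distinct edge sets have distinct lengths. To arrange this, round lengths up to multiples of $\varepsilon$ and add $\varepsilon2^{-i}$ to the $i$-th edge. This costs a factor $1+2\varepsilon$. Shortest paths are then unique in every subgraph, so **two shortest paths of the same subgraph meet in at most one subpath**.

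We use three classical facts.

- **(F1)** [LT, Th] Take a rooted spanning tree of a planar graph with nonnegative vertex weights. There are three root paths whose deletion leaves components of at most half the total weight.
- **(F2)** [Fr, AST] For fixed $h$ and any $r\ge1$, the $M$ edges of a simple $K_h$-minor-free graph can be partitioned into pieces of $O(r)$ edges. The number of vertices shared between pieces, counted with multiplicity, is $O(M/\sqrt r)$.
- **(F3)** [DV] A graph of Euler genus $g$ with $M$ edges and maximum degree three can be made planar by deleting $O(\sqrt{gM})$ edges.

## 3. Routing to a path

In this section $J$ is a connected plane graph with at most $n$ vertices. Its distances are $d$ and its shortest paths are $\pi(\cdot,\cdot)$.

Let $Q=x_0\dots x_p$ be a *one-sided* path: all other edges at its interior vertices lie on the same side of it. Then $Q$ runs along a face, and the Jordan curve theorem gives:

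**(X)** If $y_1<y_2<y_3<y_4$ along $Q$, every $y_1$–$y_3$ path meets every $y_2$–$y_4$ path.

Put $e_i=x_{i-1}x_i$ and
$$\Delta_i(a)=d(a,x_i)-d(a,x_{i-1}),\qquad f_{ab}(v)=d(a,v)-d(b,v).$$
By the triangle inequality, $f_{ab}$ is nondecreasing along shortest paths from $a$, and nonincreasing along shortest paths from $b$. For $H\subseteq J$, let $\operatorname{err}(a,x)=d_H(a,x)-d(a,x)$.

**Lemma 5.** The sequence $\Delta_i(a)-\Delta_i(b)$ has no four terms of strictly alternating sign. Hence $\sum_i|\Delta_i(a)-\Delta_i(b)|\le6\,d(a,b)$.

*Proof.* These terms are the increments of $f=f_{ab}$ along $Q$. Suppose four of them alternate. After possibly exchanging $a$ and $b$, there are $y_1<\dots<y_5$ with
$$f(y_1)<f(y_2)>f(y_3)<f(y_4)>f(y_5).$$
After possibly reversing $Q$, we have $f(y_2)\le f(y_4)$. Then $f<f(y_2)$ on $\pi(a,y_1)\cup\pi(a,y_3)$, while $f\ge f(y_2)$ on $\pi(b,y_2)\cup\pi(b,y_4)$. This contradicts (X).

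So $f$ has at most three monotone pieces. The bound follows from $|f|\le d(a,b)$. ∎

The next lemma is a form of the Monge inequality for sources that need not lie on the face.

**Lemma 6.** Suppose $p\ge1$. For any vertices $a,b$ there is an edge $e_{ab}$ of $Q$ with the following property. Let $I$ be a subpath of $Q$ not containing $e_{ab}$, and let $H$ contain the shortest paths from $a$ to both ends of $I$. Then for every $x\in I$,
$$\operatorname{err}(a,x)\le \operatorname{err}(b,x)+\sum_{e_i\in I}|\Delta_i(a)-\Delta_i(b)|.$$

*Proof.* Let $W_I$ be the union of the shortest paths from $a$ to the ends of $I$. By (X), a path avoiding $W_I$ cannot join an interior vertex of $I$ to a vertex of $Q$ that is not interior to $I$. Call $I$ *bad* if some path from $b$ to a vertex of $I$ avoids $W_I$. That vertex is then interior to $I$.

We claim that any two bad subpaths share an edge. Suppose $I,I'$ are bad and edge-disjoint, with witness paths $\gamma,\gamma'$.

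If $\gamma$ meets $W_{I'}$, continue from the meeting point along $W_{I'}$, away from $a$, to an end of $I'$. This continuation avoids $W_I$, because $W_I$ is closed under taking ancestors in the shortest-path tree of $a$. We have joined the interior of $I$ to an end of $I'$ while avoiding $W_I$, a contradiction.

Otherwise $\gamma\cup\gamma'$ avoids $W_{I'}$ and joins the interior of $I'$ to the interior of $I$, again a contradiction.

By the Helly property of intervals, some edge $e_{ab}$ lies in all bad subpaths.

Now let $I$ avoid $e_{ab}$, and assume $\operatorname{err}(b,x)$ is finite. A shortest $b$–$x$ path in $H$ meets $\pi(a,y)$ at some vertex $w$, where $y$ is an end of $I$. Therefore
$$d_H(a,x)\le d(a,w)+d_H(b,x)-d(b,w)\le f_{ab}(y)+d_H(b,x).$$
Equivalently, $\operatorname{err}(a,x)\le\operatorname{err}(b,x)+f_{ab}(y)-f_{ab}(x)$. ∎

**Lemma 7 (routing).** Let $L>0$, $|Q|\le L$ and $0<\delta<1$. Put $t=1+\lceil\log_2n\rceil$.

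(a) For any set $A$ of $s$ vertices, there are $O(s^2+t^2/\delta)$ shortest paths from $A$ to vertices of $Q$ whose union with $Q$ has $\operatorname{err}\le\delta L$ on $A\times Q$.

(b) For any path $Q'$ of length at most $L$, there are $O(t^2/\delta)$ shortest paths from vertices of $Q'$ to vertices of $Q$ whose union with $Q\cup Q'$ has $\operatorname{err}\le\delta L$ on $Q'\times Q$.

*Proof.* Put $\eta=\delta L/(t+2)$. Both parts use the following scheme.

Suppose that for each $x_i$ we have a rooted tree $\tau_i$ on a source set $A$, with at most $t$ levels. A source $a$ *changes* at $e_i$ if its parent (possibly none) differs between $\tau_{i-1}$ and $\tau_i$. Its *cost* at $e_i$ is $|\Delta_i(a)-\Delta_i(b)|$ if $b$ is its parent in $\tau_i$, and $2|e_i|$ if it is the root. Let $X$ be the total number of changes and $W$ the total cost.

For each $a$, split $Q$ into subpaths in three steps.

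1. Remove the edges at which $a$ changes.
2. On each remaining subpath the parent $b$, if any, is fixed. Remove $e_{ab}$ if it lies on that subpath.
3. Scan each remaining subpath. Remove an edge whenever the cost accumulated since the last removal, including this edge, exceeds $\eta$.

Over all sources this gives at most $2(|A|+X)+W/\eta$ subpaths, each of cost at most $\eta$. Select the shortest paths from each source to the ends of its subpaths.

The root of $\tau_i$ has error at most $\eta$ at $x_i$, by walking along $Q$. By Lemma 6, every other source has error at most $\eta$ more than its parent. So all errors on $A\times Q$ are at most $t\eta$.

*Part (a).* The case $p=0$ is trivial. Let $\prec_0$ order $A$ by $\Delta_1$. For $i\ge1$, let $\prec_i$ order $A$ by $\Delta_i$, breaking ties by $\prec_{i-1}$. Let $\tau_i$ be a balanced binary search tree of one fixed shape, filled in the order $\prec_i$.

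A pair of sources reverses its order only at a strict inequality, so by Lemma 5 it does so at most three times. The whole sequence of orders is therefore obtained by $O(s^2)$ adjacent transpositions. Each transposition changes at most six parents, so $X=O(s^2)$.

The tree edges between two consecutive levels span non-overlapping intervals of the order, and $|\Delta_i|\le|e_i|$. Hence the total cost at $e_i$ is at most $2t|e_i|$, and $W\le2tL$.

*Part (b).* Choose a set $A$ of at most $1+L/\eta$ vertices of $Q'$ such that every vertex of $Q'$ is within $\eta$ of $A$ along $Q'$. For all $i$, use the same balanced search tree, ordered along $Q'$. Then $X=0$, and Lemma 5 gives $W\le2L+6tL$. The other vertices of $Q'$ incur additional error at most $2\eta$. ∎

## 4. A dissection by geodesics

In Sections 4 and 5, $G$ is a connected simple plane graph with $n\ge3$. Put
$$s=\lceil\varepsilon^{-1/2}\rceil,\qquad K=k/s,\qquad\Lambda=\log(n\Phi/\varepsilon).$$
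The notation $\tilde O$ hides powers of $\Lambda$. We assume $k\ge s$.

Let $\mu(v)\ge1$ be the distance from $v$ to its $s$-th nearest terminal. Process the vertices in order of increasing $\mu$. Make $v$ a *centre* if its $s$ nearest terminals are disjoint from those of all earlier centres. The set $C$ of centres satisfies $|C|\le K$ and $d(v,C)\le2\mu(v)$.

Define the 1-Lipschitz function $\rho(v)=1+d(v,C)$. Since $\rho\le3\mu$,
$$\text{fewer than $s$ terminals are at distance less than $\rho(v)/3$ from $v$.} \tag{3}$$

The geodesics from the vertices to their nearest centres form a spanning forest $F$ rooted at $C$. We call its trees *cells*.

**Lemma 8.** There is a union $S$ of $O(K)$ root paths of $F$ such that every component $U$ of $G-S$ has at most $s$ terminals, and $U$ together with its neighbours meets at most four cells.

*Proof.* Triangulate $G$, for this proof only. Let $Z$ be the dual graph, restricted to the duals of edges outside $F$. It is connected because $F$ is a forest, and it has cycle rank $|C|-1$ by Euler's formula. Fix a rooted spanning tree of $Z$, and assign each terminal to an incident triangle.

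Select the following triangles:

- both ends of each non-tree edge of $Z$;
- one triangle at each centre;
- at most $k/s$ triangles, chosen greedily from the bottom up, whose removal leaves subtrees with at most $s$ assigned terminals.

Close this set under lowest common ancestors. It then has $O(K)$ members. Each component $X$ of the rest of $Z$ has at most two $Z$-edges leaving it, and these lead to selected triangles. Let $S$ be the union of the root paths of the corners of selected triangles.

Let $\partial X$ consist of the edges with a triangle of $X$ on exactly one side. All degrees in $\partial X$ are even, and at most two of its edges lie outside $F$. So the leaves of the forest $\partial X\cap F$ are among the at most four ends of those edges. These ends are corners of selected triangles. Hence $\partial X$ has all its vertices in $S$ and meets at most four cells.

If a vertex is incident with $X$ but is not on $\partial X$, then all its triangles belong to $X$. It is therefore not a centre, and its parent in $F$ is again incident with $X$. Thus the root path of every vertex incident with $X$ reaches $\partial X$. So these vertices lie in at most four cells.

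Finally, all triangles at a vertex outside $S$ belong to a single $X$. The same then holds for all triangles at vertices of $U$, which gives both claims. ∎

We now delete vertex-disjoint geodesics, called *walls*, one after another. The *region* $R_P$ of a wall $P$ is the component containing $P$ just before its deletion. The components remaining at the end are *leaves*.

Any two regions or leaves are nested or disjoint. Every neighbour of a region or leaf lies on a wall whose region contains it. Let $\nu(P)$ be the number of cells that $P$ meets.

**Lemma 9 (dissection).** The walls can be chosen so that:

1. they cover the vertices of $S$;
2. every vertex lies in at most $D=\tilde O(1)$ regions;
3. $\sum_P\nu(P)=\tilde O(K)$.

The proof adapts the "free cuts" of binary space partitions [PY].

*Proof.* Subtract from each root path of $S$ the earlier ones. This partitions the vertices of $S$ into $O(K)$ geodesics, called *spokes*, each inside one cell. Mark the ends of all spokes. A *strand* of a current component $R$ is a maximal subpath of a spoke inside $R$.

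To *cut* $R$ along at most three disjoint geodesics means to delete, as walls, their maximal subpaths inside $R$.

**Construction.** We work in phases. At the start of each phase, every strand contains a mark. In a phase, each component $R$ with $w_R\ge1$ marks is treated in two steps.

*Step 1.* Apply (F1) to a fixed shortest-path tree of $G$, with unit weights on the marks of $R$. Make the three root paths disjoint by subtraction, and cut $R$ along them. Every new component $R'$ has at most $w_R/2$ marks.

*Step 2.* Call the unmarked strands of $R'$ *chords*. We delete all of them, in the following order.

In phase $i$, consider the at most $3i$ root paths used in Step 1 for components containing $R'$. They are disjoint from $R'$. By subtraction, partition their vertices into disjoint geodesics $V_1,\dots,V_m$, with $m\le3i$.

A chord has two neighbours along its spoke. Both were deleted in some Step 1, since Step 2 only deletes entire strands. They lie on two *different* paths $V_\alpha,V_{\alpha'}$, because a spoke meets a geodesic in at most one subpath. Call $\{\alpha,\alpha'\}$ the *type* of the chord.

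Handle the types one at a time. After contracting $V_\alpha$ and $V_{\alpha'}$, the chords of this type in a current component extend to internally disjoint paths between two vertices. If there is just one, cut along it. Otherwise, two of them form a closed curve with at most half of these chords on either side; cut along those two. Each resulting component lies on one side of the curve. Recursing to depth $O(\Lambda)$ deletes all chords of this type.

After Step 2, every strand again contains a mark. After $O(\Lambda)$ phases no marks remain, so no strands remain. This proves claim 1.

**Depth.** There are $O(\Lambda)$ phases and $O(\Lambda^2)$ types per phase. So the cuts of components containing any given vertex use at most $D_0=O(\Lambda^4)$ geodesics.

Suppose $R$ is cut along $\Gamma$. The neighbours of $R$ lie on at most $D_0$ earlier geodesics, all disjoint from $R$, and $\Gamma$ meets each of them in at most one subpath. Thus $\Gamma$ yields at most $D_0+1$ walls. Claim 2 follows with $D=D_0(D_0+1)$.

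**Cells.** At the start of a phase, $R$ has at most $w_R$ strands. Each geodesic of Step 1 meets each strand in at most one subpath. Hence there are at most $4w_R$ chords, each with $\nu=1$.

For the same reason, the walls of Step 1 split into $O(D_0+w_R)$ subpaths, each of which lies in a spoke or avoids $S$. By Lemma 8, each subpath meets at most four cells. Since $\sum_Rw_R=O(K)$ in every phase, claim 3 follows. ∎

## 5. The planar bound with logarithmic factors

**Proposition 10.** A planar graph with lengths in $[1,\Phi]$ has a $(1+\varepsilon)$-spanner with $\beta=O(k\varepsilon^{-3/2}\Lambda^{O(1)})$.

We may assume that $G$ is connected and simple, with $n\ge3$. If $k<s$, take all geodesics between terminals; then (2) gives $\beta\le k^4\le ks^3$. Otherwise, take the dissection of Lemma 9 and put $\delta=\varepsilon/D$.

### Blocks and rooms

Partition the vertices of each wall greedily into subpaths called *blocks*. A block $B$ starts at a vertex $v_B$ and extends as far as possible subject to $|B|\le\rho_B/100$, where $\rho_B=\rho(v_B)$. Its *zone* is the ball of radius $\rho_B/10$ about $v_B$. Two blocks are *near* if their zones meet. In that case their $\rho$-values differ by a factor at most $11/9$.

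On one wall, the first vertices of blocks with $\rho_B\ge r$ are more than $r/100$ apart. Since the wall is a geodesic, only $O(1)$ of them lie in any ball of radius $O(r)$. This has two consequences.

- **(B1)** A block is near $O(1)$ blocks of any given wall.
- **(B2)** A cell meets $O(\Lambda)$ blocks of any given wall.

For (B2), note that a block meeting the cell of $c$ has $d(v_B,c)\le2\rho_B$, and consider each dyadic range of $\rho_B$ separately.

By (B2) and Lemma 9, there are $N=\tilde O(K)$ blocks. By Lemmas 8 and 9 and (B2), each leaf has at most $s$ terminals and is adjacent to $O(D\Lambda)$ blocks.

Group the leaves by their sets of adjacent blocks. There are $O(N)$ groups. Indeed, after contracting all blocks and leaves, planarity allows at most $2N$ leaves with three or more neighbours, and at most $3N$ distinct neighbourhoods of size two.

Split the groups further into $O(N+K)$ *rooms*, each a union of leaves with at most $2s$ terminals in total. For each of the at most $3N$ pairs of adjacent blocks, add an empty room and declare it adjacent to that pair.

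### The spanner

Let $B'$ be a block and $W$ a vertex set disjoint from it. Choose one of the two sides of $B'$. Take $G[W]$, the path $B'$, and the edges from $W$ that reach $B'$ on the chosen side. Edges at the ends of $B'$ count for both sides. Let $J(W,B')$ be the component of this graph containing $B'$.

The path $B'$ is one-sided in $J(W,B')$. All applications of Lemma 7 below have $Q=B'$ and are made separately for the two sides.

The spanner $H$ consists of all walls and the following paths.

**(i) Close pairs.** Include the geodesic between terminals $a,b$ whenever $d(a,b)\le\rho(a)/100$. By (3), there are at most $ks$ such *close geodesics*.

**(ii) Block paths.** Let $B$ be a block of the wall $P$. A *hop* from $B$ is a geodesic of length at most $\rho_B/50$ that starts in $B$ and has exactly its last vertex outside $R_P$. For every block $B'$ and side at which some hop from $B$ arrives, include the paths of Lemma 7(b) in $J(R_P,B')$, with $Q'=B$ and $L=\rho_B$.

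Each such $B'$ is near $B$ and lies on a wall whose region contains $R_P$. By (B1), there are $O(D)$ choices of $B'$. Each included path has length at most $|B|+\rho_B/50+|B'|\le\rho_B/20$, so it stays in the zone of $B$.

**(iii) Room paths.** For every room $Y$, include:

- the shortest paths in $G[Y]$ between terminals of $Y$, where they exist;
- for each adjacent block $B'$, the paths of Lemma 7(a) in $J(Y,B')$, from the terminals of $Y$ in that graph, with $L=\rho_{B'}$;
- for distinct adjacent blocks $B,B'$, the paths of Lemma 7(b) in $J(Y\cup B,B')$, provided this graph contains $B$, with $Q'=B$ and $L=\rho_B+\rho_{B'}$.

Each block and each room contributes $\tilde O(s^2+1/\delta)=\tilde O(1/\varepsilon)$ paths.

### Stretch

Let $a,b$ be terminals with $d(a,b)>\rho(a)/100$. Partition their geodesic $\pi$ into pieces $\pi_1,\dots,\pi_q$ by the rule used for blocks. Let $\rho_i$ be the value of $\rho$ at the first vertex of $\pi_i$.

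The greedy rule gives $\sum_{i<q}\rho_i\le100\,d(a,b)$. Also $\rho_q\le\rho(a)+d(a,b)$. Hence
$$\sum_i\rho_i\le201\,d(a,b).$$
Every block $B$ meeting $\pi_i$ satisfies $99/101\le\rho_B/\rho_i\le101/99$.

Suppose $\pi_i$ meets a wall. Let $u,u'$ be its first and last wall vertices, and let $P^*$ be the earliest-deleted wall that it meets.

Walk along $\pi_i$ from $u$ towards $P^*$. From a vertex on a wall $P\ne P^*$, continue to the first vertex outside $R_P$. This happens no later than reaching $P^*$, which is disjoint from $R_P$. The traversed subpath is a hop, and it ends on a wall with a strictly larger region. So at most $D$ hops reach $P^*$.

The same holds starting from $u'$. Between the two arrival points, $\pi_i$ follows $P^*\subseteq H$. By (ii), each hop can be replaced in $H$ with error $O(\delta\rho_i)$. Thus
$$d_H(u,u')\le d(u,u')+O(D\delta\rho_i).$$

Remove these subpaths $\pi[u,u']$ from $\pi$. Each remaining portion is a single edge between wall vertices, or has all its non-wall vertices in one leaf. If both its ends lie in one block, it lies in that block. Otherwise (iii) replaces it, with error at most $\delta$ times the sum of $\rho_B$ over its end blocks. In particular, the error is zero if $\pi$ meets no wall.

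Each piece $\pi_i$ is charged by at most two such portions. The total error is therefore $O(D\delta\sum_i\rho_i)=O(\varepsilon)\,d(a,b)$.

### Cycle rank

Blocks are geodesics, so each path in (ii) or (iii) meets its target block only in a final subpath. A path of the last kind in (iii) also meets its source block only in an initial subpath.

Remove these subpaths and the at most two edges attaching them. What remains, if anything, is the path's *core*. A core from (ii) starts in $B$ and is a shortest path of $G[R_P]$. A core from (iii) is a shortest path within a leaf.

The *bundle* of a block consists of the block itself and its cores. The bundle of a room consists of its cores. Thus $H$ is the union of the bundles, the close geodesics, and $\tilde O(K/\varepsilon)$ further edges. Each further edge adds at most one to $\beta$. We apply (2) to the rest.

*Any two of these paths have $\kappa\le D+1$.* Each is a shortest path in a *host*, which is a region, a leaf, or $G$. If two paths meet, their hosts are nested, say $R\subseteq R'$. The neighbours of $R$ in $R'$ lie on at most $D$ walls, each contained in $R'$. A shortest path of $R'$ meets each of these walls in at most one subpath, so it meets $R$ in at most $D+1$ subpaths. Each of those is shortest in $R$, and so meets a shortest path of $R$ in at most one subpath.

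*Only $\tilde O(K)$ pairs of bundles meet.* Suppose the bundles of blocks $B\subseteq P$ and $B_1\subseteq P_1$ meet, with $R_P\subseteq R_{P_1}$. Then $B_1$ is near $B$. By (B1), each $B$ allows $O(D)$ choices of $B_1$.

Suppose instead that the bundle of $B_1$ meets a room $Y$. Its paths start in $B_1$, so it meets a block $B$ adjacent to $Y$. Then $B\subseteq R_{P_1}$ and $B_1$ is near $B$. So each room allows $\tilde O(1)$ choices of $B_1$. Bundles of different rooms are disjoint.

*Each bundle, and each close geodesic, meets $O(s^2)$ close geodesics.* A close geodesic meeting the ball of radius $\rho(v)/10$ about $v$ has length at most $\rho(v)/90$. Both its ends are then at distance less than $\rho(v)/3$ from $v$. By (3), there are fewer than $s^2$ such geodesics. This handles block bundles and close geodesics.

For room bundles the bound holds up to a factor $\tilde O(1)$. A close geodesic meeting a room either meets one of its $\tilde O(1)$ adjacent blocks or joins two of its at most $2s$ terminals.

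Altogether, counting also the pairs of paths within one bundle,
$$\beta(H)=\tilde O\big(K\varepsilon^{-2}+K\varepsilon^{-1}s^2+ks^3\big)=\tilde O(k\varepsilon^{-3/2}).$$
Rescaling $\varepsilon$ by a constant proves Proposition 10. ∎

## 6. Removing the dependence on $n$ and $\Phi$

Let $\mathcal G$ be a proper minor-closed class. Assume there are constants $\gamma,c\ge1$ with the following property.

**(H)** For $0<\delta\le1/2$, every $n$-vertex graph in $\mathcal G$ with $k$ terminals and lengths in $[1,\Phi]$ has a $(1+\delta)$-spanner with $\beta=O(k\delta^{-\gamma}\log^c(n\Phi/\delta))$.

By Proposition 10, planar graphs satisfy (H) with $\gamma=3/2$.

The $K_h$-minor-free graphs satisfy (H) for some $\gamma$ by [CC, Theorem 1.1], quoted in the introduction. Their minor is obtained by overlaying paths of $G$ and suppressing vertices of degree two [CC, §1.2], so it is a spanner in our sense.

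We first remove $\Phi$ by a shifting argument, at the price of keeping a small fraction of the edges.

**Lemma 11.** Assume (H). Every $G\in\mathcal G$ with $M\le r$ edges and arbitrary positive lengths has a $(1+2\delta)$-spanner with
$$\beta\le M/12+O(k\delta^{-\gamma}\log^c(r/\delta)).$$

*Proof.* Put $X=r/\delta$, and give each edge $e$ the level $\lfloor\log_X|e|\rfloor$. After scaling by a power of $X$, at most $M/12$ edges have level divisible by 12. Call them *buffer edges*. *Band $j$* consists of levels $12j+1,\dots,12j+11$.

Obtain $G_j$ by contracting all edges of level below $12j$ and deleting all edges of level above $12j+12$. Its edge lengths have ratio at most $X^{13}$. Apply (H) to each component containing at least two images of terminals. Let $H_j$ be the union of the resulting spanners, and let $k_j$ be the number of terminal images involved.

Let $p_i$ count the components containing terminals in the spanning subgraph of edges of level below $i$. Then $k_j\le2(p_{12j}-p_{12j+13})$. Summing over even and odd $j$ separately gives $\sum_jk_j\le4k$.

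Build $H$ in order of increasing $j$. We maintain that the edges of level below $12j$ define the same components in $H$ as in $G$. At stage $j$, add the following edges in order.

1. The edges of $H_j$ in band $j$. By the invariant, these increase $\beta$ by at most $\beta(H_j)$.
2. All edges of level $12j$. Each increases $\beta$ by at most one.
3. Further edges of band $j$, as long as they join distinct components. This restores the invariant without changing $\beta$.

Thus $\beta(H)\le M/12+\sum_j\beta(H_j)$. Also, $H$ contains every edge of every $H_j$, since it contains all buffer edges.

Let $a,b$ be terminals at distance $d\in[X^{12j+1},X^{12j+13})$. Their shortest path uses no edge deleted in forming $G_j$. So $H_j$ joins their images by a path of length at most $(1+\delta)d$. Lift this path to $H$, using the invariant inside the contracted components. This adds length at most $MX^{12j}\le\delta d$. ∎

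### Proof of Theorems 1 and 3

Repeatedly sparsifying the pieces of a division is an idea from [CKT, CC]. Here we choose the errors to form a geometric series, so the number of rounds does not enter the bound.

For Theorem 1, let $\mathcal G$ be the planar graphs. For Theorem 3, let $\mathcal G$ be the $K_h$-minor-free graphs, set $g=0$, and omit the planarization below. Put $\ell=\log(2/\varepsilon)$ and
$$M^*=A\big(k\varepsilon^{-\gamma}\ell^{c}+g\varepsilon^{-2\gamma}\ell^{2c}\big),$$
where $A$ is a large constant.

Suppose the current reduced graph $G$ has $M=tM^*$ edges, with $t>1$. Set $\delta=\varepsilon t^{-1/(4\gamma)}$. We find a $(1+2\delta)$-spanner of size at most $M/2$.

A *splitting* of $G$ is a graph with the same edges, from which $G$ is recovered by identifying vertices. Its *cost* is the number of its vertices involved in identifications.

**Planarization.** There is a planar splitting of cost $O(\sqrt{gM})$. To obtain it, expand each vertex of degree above three into a path that follows the rotation of the embedding, and apply (F3). Contract the surviving edges of the new paths. Restore each deleted original edge as an isolated edge. Each deletion contributes $O(1)$ to the cost.

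**Division.** Put $u=M/(k+g)$ and apply (F2) with $r=u^2$. We obtain a splitting $G^\circ$ whose components belong to $\mathcal G$ and have $O(u^2)$ edges each. Since $g\le M$, its cost is
$$b=O(\sqrt{gM}+k+g)=O(k+\sqrt{gM}).$$

**Sparsification.** As terminals of $G^\circ$, take all copies of original terminals and all vertices involved in identifications. There are at most $k+b$ of them. Apply Lemma 11 to every component, and then undo the splitting, which increases $\beta$ by at most $b$.

Every path between terminals of $G$ decomposes into paths between terminals of $G^\circ$. So the result is a $(1+2\delta)$-spanner. By (1), after reduction its size is at most
$$M/4+O\big((k+\sqrt{gM})\,\delta^{-\gamma}\log^c(u/\delta)\big). \tag{4}$$

The definitions of $M^*$ and $\delta$ give
$$k+\sqrt{gM}\le\frac{2M\varepsilon^\gamma}{\ell^c\sqrt{At}},\qquad \delta^{-\gamma}=\varepsilon^{-\gamma}t^{1/4},\qquad\log(u/\delta)=O(\ell\log(2At)).$$
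The second term of (4) is therefore $O\big(M\log^c(2At)/(At)^{1/4}\big)$, with a constant independent of $A$. For large $A$ it is at most $M/4$, as required.

**Iteration.** Repeat until at most $M^*$ edges remain. The value of $t$ at least halves in every round, and it exceeds 1 in the last round. The values of $\delta$ therefore sum to at most
$$\varepsilon\sum_{j\ge0}2^{-j/(4\gamma)}=O(\varepsilon).$$
So the total stretch is $1+O(\varepsilon)$. Undoing the suppressions gives a subgraph of the original graph, and rescaling $\varepsilon$ proves both size bounds.

There are logarithmically many rounds, and every construction used for Theorem 1 takes polynomially many arithmetic operations. ∎

## 7. The lower bound

*Proof of Theorem 2.* Let $s=\lfloor\varepsilon^{-1/2}\rfloor\ge4$. Place $s$ terminals in convex position so that no three of the segments joining them share an interior point. Draw all $N=\binom s2<1/\varepsilon$ segments, and make each of the $\binom s4$ crossings a vertex.

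For a vertex $v$, let $\varphi(v)\in\{-1,0,1\}^N$ record its position relative to the $N$ supporting lines. Give each edge $uv$ the positive length $\|\varphi(u)-\varphi(v)\|_1$.

Every coordinate is monotone along the segment joining two terminals $a,b$. That segment therefore has length $\|\varphi(a)-\varphi(b)\|_1\le2N$.

Any other $a$–$b$ path leaves the line $ab$. Along it, the coordinate of that line goes from $0$ to $\pm1$ and back, so the path is longer by at least 2. Since $2N\varepsilon<2$, every $(1+\varepsilon)$-spanner contains every segment, and so has size $\Omega(s^4)$.

Take $\lfloor k/s\rfloor$ copies, join them by bridges, and add any remaining terminals as pendant vertices. Every spanner then has size $\Omega(ks^3)=\Omega(k\varepsilon^{-3/2})$. ∎

## 8. Surfaces

*Proof of Corollary 4.* We first build a finite graph embedded in $\Sigma$ that realizes all terminal distances exactly and whose edges are shortest paths. Start with the terminals, and treat the pairs one at a time.

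Follow a shortest path $\pi$ for the current pair. Whenever the current point lies on an existing edge $e$ that $\pi$ meets again later, follow $e$ to the last point of $\pi$ on $e$. This does not increase the length, because $e$ is a shortest path. Otherwise, follow $\pi$ to its next point on the existing graph.

Each existing edge is left for good after one such visit. So we add only finitely many arcs, and their interiors are disjoint from the existing graph. Subdivide existing edges at the ends of these arcs.

The final graph has Euler genus at most $g$, and Theorem 1 applies to it.

In the hyperbolic plane, let $V$ be the vertex set of the reduced spanner. Replace every edge by the shortest path in its homotopy class, treating the points of $V$ as obstacles that may be touched. Lengths do not increase.

In the Euclidean plane, shortest homotopic representatives of non-crossing arcs are non-crossing polygonal paths with corners in $V$ (see [EKL]). The same holds in the hyperbolic plane. In the Klein model, being locally shortest among point obstacles is the same condition for both metrics.

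After subdivision at the points of $V$, the union of these paths is a plane straight-line graph on $V$. It has at most $3|V|$ edges. ∎
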